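\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\fs}{\dim^\theta_{\mathrm{F}}}
\newcommand{\fd}{\dim_{\mathrm{F}}}
\newcommand{\sd}{\dim_{\mathrm{S}}}

\title{The Fourier spectrum of typical self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Fourier dimension, and the whole Fourier spectrum, of the Bernoulli convolution $\nu_\lambda$ for Lebesgue almost every $\lambda<e^{-1/2}$. In this range, which includes the singular range $\lambda<1/2$, this identifies the optimal exponent in Erd\H{o}s's 1940 theorem on power Fourier decay. The spectrum has a phase transition, below which it is affine with slope one. For homogeneous self-similar measures with arbitrary digits and weights, the same formula holds for almost every sufficiently small contraction ratio. It is an upper bound for all ratios in $(0,1)$ outside a set of Hausdorff dimension zero.
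\end{abstract}

\maketitle
\tableofcontents

\section{Fourier decay of self-similar measures: main results}

The Bernoulli convolution $\nu_\lambda$ is the law of $\sum_{j\geq0}a_j\lambda^j$, where the $a_j\in\{0,1\}$ are independent and unbiased. Its Fourier transform is an explicit product of cosines, but the size of this product is hard to determine. Erd\H{o}s proved that it does not tend to zero when $1/\lambda\neq2$ is a Pisot number \cite{E39}, and that it decays like some power for almost every $\lambda$ \cite{E40}. Kahane \cite{kahane} observed that the exceptional set in the second result has Hausdorff dimension zero. The Erd\H{o}s--Kahane argument has since been quantified and extended in many ways, see \cite{sixty,tsujii,mosquera,solomyak}. Explicit rates are known for certain algebraic parameters \cite{dai}, and self-similar measures with very slow decay are constructed in \cite{baker}. As far as we are aware, the true exponent of decay, that is, the Fourier dimension, has not been found for any set of parameters of positive measure.

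Fraser \cite{fraser} placed the Fourier dimension at one end of a continuous family of dimensions, the \emph{Fourier spectrum} $\fs$, and asked for its value on self-similar measures \cite[Question 4.5]{fraser}. Two kinds of sharp information were available for typical parameters. Transversality gives the expected lower bound at $\theta=1$ on an interval of parameters \cite{peresschlag}. Shmerkin's theorem on $L^q$ dimensions \cite{shmerkin}, applied to convolution powers, determines $\min\{\theta,\fs\nu_\lambda\}$ when $1/\theta$ is an integer. The second kind of information does not reach the Fourier dimension, which is governed by the part of the spectrum lying \emph{above} the line of slope one through the origin.

In this paper we find the whole spectrum. For any digits and weights we give a formula which is an upper bound outside a zero-dimensional set of contraction ratios, and which is exact for almost every ratio satisfying an explicit inequality (Theorem \ref{main}). For Bernoulli convolutions the inequality holds whenever $\lambda<e^{-1/2}=0.606\ldots$ (Corollary \ref{bernoulli}). The formula also gives the exact smoothness of every convolution power (Corollary \ref{powers}). We do not obtain the exact Fourier dimension for $\lambda$ close to $1$. There our bounds for Bernoulli convolutions differ by a factor which tends to $2$.

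\subsection{Background: the Fourier spectrum}

The notation $A\lesssim B$, or $A=O(B)$, means that $|A|\leq CB$ for a constant $C$, and subscripts record further dependence of $C$. If $A\lesssim B\lesssim A$ we write $A\approx B$. Logarithms are natural, and integrals over tori are taken with respect to Haar probability measure.

Let $\nu$ be a finite Borel measure on $\R$ and $\widehat\nu(\xi)=\int e^{-2\pi i\xi x}\,d\nu(x)$. Following \cite{fraser}, put
\[
\fs\nu=\sup\Big\{s\geq0:\int_\R|\widehat\nu(\xi)|^{2/\theta}|\xi|^{s/\theta-1}\,d\xi<\infty\Big\}\qquad(0<\theta\leq1)
\]
and
\[
\dim^0_{\mathrm F}\nu=\fd\nu=\sup\{s\geq0:|\widehat\nu(\xi)|\lesssim|\xi|^{-s/2}\}.
\]
The value at $\theta=1$ is the Sobolev dimension $\sd\nu$. For compactly supported $\nu$ the spectrum is continuous, non-decreasing and concave \cite{fraser}, and it satisfies $\fs\nu\leq\fd\nu+\theta$ \cite{carnovale}.

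\subsection{The formula}

Fix a finite set of digits $\mathcal D\subset\R$ with at least two elements, and positive weights $(p_a)_{a\in\mathcal D}$ with sum $1$. For $\lambda\in(0,1)$, let $\nu_\lambda$ be the law of $\sum_{j\geq0}a_j\lambda^j$, where the $a_j$ are independent and equal to $a$ with probability $p_a$. Throughout,
\[
\beta=1/\lambda\qquad\text{and}\qquad\chi=\log\beta.
\]
For $q>0$ define
\[
P(q)=\log\lim_{T\to\infty}\frac1T\int_0^T\Big|\sum_{a\in\mathcal D}p_ae^{2\pi iax}\Big|^q\,dx,\qquad H(q)=qP'(q)-P(q).
\]
We will see that $H$ increases from $0$ to $\infty$. Let $q_c$ be the solution of $H(q_c)=\chi$, let $\theta_c=2/q_c$, and set
\[
\Delta_\lambda(\theta)=
\begin{cases}
\theta-2P'(q_c)/\chi,&0\leq\theta\leq\theta_c,\\[1mm]
-\theta P(2/\theta)/\chi,&\theta\geq\theta_c.
\end{cases}
\]
The first branch is the tangent of slope one to the second.

\begin{thm}\label{main}
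Fix the digits and weights.
\begin{enumerate}
\item For all $\lambda\in(0,1)$ outside a set of Hausdorff dimension zero, and all $\theta\in[0,1]$,
\[
\min\{\theta,\Delta_\lambda(\theta)\}\leq\fs\nu_\lambda\leq\Delta_\lambda(\theta).
\]
\item For almost all $\lambda\in(0,1)$, all $\theta\in[0,1]$ and all $t>0$ with $t\geq\theta$,
\[
\fs\nu_\lambda\geq\theta-t+t\min\{-P(2/t)/\chi,\,2\}.
\]
\item For almost all $\lambda\in(0,1)$ satisfying
\begin{equation}\label{condition}
-q_cP'(q_c)\leq\chi,
\end{equation}
we have $\fs\nu_\lambda=\Delta_\lambda(\theta)$ for all $\theta\in[0,1]$. Moreover, \eqref{condition} holds for all sufficiently small $\lambda$.
\end{enumerate}
\end{thm}

The second branch of $\Delta_\lambda$ is what one would get if the factors of $\widehat{\nu_\lambda}$ were independent. However, a product of $N$ factors has only about $\beta^N$ essentially different values, so one does not expect to see events of probability below $\beta^{-N}$. This produces the first branch. The same mechanism causes the freezing transition in Derrida's random energy model \cite{derrida}.

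\begin{cor}\label{bernoulli}
Let $\nu_\lambda$ be the Bernoulli convolution. For almost all $\lambda<e^{-1/2}$ the Fourier spectrum of $\nu_\lambda$ is $\Delta_\lambda$, and
\[
\fd\nu_\lambda=\max_{q>0}\ \frac2q\left(\frac{1}{\log(1/\lambda)}\log\frac{\sqrt\pi\,\Gamma(q/2+1)}{\Gamma(q/2+1/2)}-1\right).
\]
For all $\lambda\in(0,1)$ outside a set of Hausdorff dimension zero, the right hand side is an upper bound for $\fd\nu_\lambda$.
\end{cor}

Numerically, \eqref{condition} continues to hold up to $\lambda\approx0.66$. The formula gives about $0.060$ for $\lambda$ near $1/3$ and about $0.226$ for $\lambda$ near $1/2$. It is asymptotic to $\pi\lambda^2/(2e\log(1/\lambda))$ as $\lambda\to0$. The parameters $1/3$ and $1/2$ themselves are exceptional, with Fourier dimensions $0$ and $2$.

Since $\sd(\nu^{*k})=k\dim_{\mathrm F}^{1/k}\nu$ by \cite[Lemma 6.2]{fraser}, we obtain the following at once.

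\begin{cor}\label{powers}
Let $\nu_\lambda$ be the Bernoulli convolution. For almost all $\lambda<e^{-1/2}$ and all integers $k\geq1$,
\[
\sd(\nu_\lambda^{*k})=
\begin{cases}
\chi^{-1}\log\big(4^k/\binom{2k}{k}\big),&2k\leq q_c,\\[1mm]
1+k\fd\nu_\lambda,&2k\geq q_c.
\end{cases}
\]
\end{cor}

\subsection{The method}

Both halves of Theorem \ref{main} come from one estimate for products $\prod_jf(\phi_j+x\beta^j)$, which is uniform in the phases $\phi_j$ and places no condition on the signs of the Fourier coefficients of $f$ (Theorem \ref{uniform}). We prove it by taking $L^q$ norms \emph{in the phases}, where a convolution structure appears. A two-dimensional version allows $\beta$ to vary along with $x$, and gives the decay (Section \ref{decaysection}). The one-dimensional version, applied to blocks of factors, shows that a greedy search for frequencies with slow decay rarely gets stuck (Section \ref{slowsection}).

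Several ingredients have earlier sources. Playing submultiplicativity against flattening under convolution is the strategy of Shmerkin \cite{shmerkin}. Proposition \ref{flat} is a flattening statement in the spirit of \cite{rossi,khalil}, and its proof adapts the multiscale central limit argument of Hochman \cite{hochman}. Recovering $\beta$ from two consecutive terms of $x\beta^j$ goes back to Erd\H{o}s \cite{E40}. The use of concentration in Lemma \ref{random} is modelled on the blowing-up method of information theory, see \cite{marton}.

\section{Products on a torus}

Translating and rescaling the digits does not change the Fourier spectrum. We may therefore assume that $0\in\mathcal D$ and that the group generated by $\mathcal D$ has a basis $\omega=(\omega_1,\dots,\omega_l)$ with $\omega_1=1$. Write each digit as $a=k_a\cdot\omega$ with $k_a\in\Z^l$. On $\G=\R^l/\Z^l$ define
\[
W(y)=\Big|\sum_ap_ae^{2\pi ik_a\cdot y}\Big|,\qquad\varphi=\log W\leq0.
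\]
Then $P(q)=\log\int_\G W^q$ by Weyl's equidistribution theorem, and
\begin{equation}\label{product}
|\widehat{\nu_\lambda}(x\beta^{N-1})|=|\widehat{\nu_\lambda}(x/\beta)|\prod_{j=0}^{N-1}W(x\beta^j\omega).
\end{equation}
We have $H'=qP''>0$ and $H(0+)=0$. The function $W$ equals $1$ only at the origin, where it has a non-degenerate maximum. Laplace's method thus gives $P(q)\to-\infty$ and $-qP'(q)\to l/2$ as $q\to\infty$. Hence $H(q)\to\infty$, and $-qP'(q)$ is bounded on $(0,\infty)$.

To deal with zeros of $W$ we use the Tur\'an--Nazarov inequality \cite{nazarov}. It states that if $h$ is an exponential sum with $n$ real frequencies, $J$ is an interval and $E\subseteq J$ has positive measure, then $\sup_J|h|\leq(C|J|/|E|)^{n-1}\sup_E|h|$ with $C$ absolute. Consequently there is $\alpha>0$ such that, for all $\psi\in\G$, intervals $J$ and $u\geq0$,
\begin{equation}\label{remez}
\big|\{x\in J:\varphi(\psi+x\omega)\leq S-u\}\big|\lesssim e^{-\alpha u}|J|,\qquad S=\sup_{x\in J}\varphi(\psi+x\omega).
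\end{equation}
If $|J|\geq1$, then $S=O(1)$ by compactness of $\G$. Averaging over $\psi$ shows that $\{\varphi\leq-u\}$ has Haar measure $O(e^{-\alpha u})$.

Given any $\omega\in\R^l$ and $\beta>1$, call $(\omega,\beta)$ \emph{Diophantine} if for every $K$ there is $C$ such that
\begin{equation}\label{dio}
\Big|\sum_{j<n}(k_j\cdot\omega)\beta^j\Big|\geq\beta^{-Cn}
\end{equation}
for all $n$ and all $k_0,\dots,k_{n-1}\in\Z^l\cap[-K,K]^l$ which are not all zero. The next lemma is standard.

\begin{lma}\label{diolemma}
If the entries of $\omega$ are rationally independent, then $(\omega,\beta)$ is Diophantine for all $\beta>1$ outside a set of Hausdorff dimension zero.
\end{lma}

\begin{proof}
Fix $K$ and a compact interval $J\subset(1,\infty)$. The sum in \eqref{dio} is $\beta^{i}Q(1/\beta)$, where $i\geq0$, the polynomial $Q$ has coefficients in a fixed finite set, and $Q(0)\neq0$. These $Q$ form a normal family on the unit disc with no zero limit. By Jensen's formula and Harnack's inequality, there is $L$ such that $|Q(1/\beta)|\gtrsim\prod|1/\beta-z_i|$ on $J$, for some collection of at most $L$ points $z_i$. For each $n$, the $\beta\in J$ violating \eqref{dio} are therefore covered by $e^{O(n)}$ intervals of length $O((\min J)^{-Cn/L})$. Those violating it for infinitely many $n$ form a set of dimension $O(1/C)$. Apart from the countably many roots of the sums, a parameter for which no $C$ works lies in all of these sets.
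\end{proof}

Let $d\in\{1,2\}$ and $B=[0,1)^d$, and put
\[
M=\beta\quad(d=1),\qquad M=\beta\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad(d=2).
\]
For $s\in\R^d$ let $w_j(s)=(M^js)_1\,\omega\in\G$. Thus $w_j(u)=u\beta^j\omega$ when $d=1$, and $w_j(u,v)=(u+jv)\beta^j\omega$ when $d=2$. We write $w(s)=(w_0(s),w_1(s),\dots)$, truncated to the length required by the context. Given $f:\G\to[0,\infty)$ and phases $\phi\in\G^n$, define
\[
F_n(\phi,s)=\prod_{j<n}f(\phi_j+w_j(s)),\qquad Z_n(\phi)=\int_BF_n(\phi,s)\,ds,\qquad\oZ_n=\sup_\phi Z_n(\phi).
\]

\begin{thm}\label{uniform}
Let $(\omega,\beta)$ be Diophantine and let $f$ be upper semicontinuous. Then
\[
\limsup_{n\to\infty}\frac1n\log\oZ_n\leq\kappa_d:=\log\max\Big\{\int_\G f,\ \beta^{-d}\max f\Big\}.
\]
\end{thm}

If $(\omega,\beta)$ is Diophantine, then so is $((\beta^j\omega)_{j<L},\beta^L)$ for every $L$. The case $d=1$ therefore also applies to functions on $\G^L$ evaluated on consecutive blocks of $L$ coordinates, with $\beta^L$ in place of $\beta$. We call this the \emph{block form} of the theorem.

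\section{Proof of the uniform estimate}

We prove Theorem \ref{uniform} first for $d=1$ and then for $d=2$. Approximating from above, we may assume that $f$ is a strictly positive trigonometric polynomial. In this section implicit constants may depend on $f$, $\omega$ and $\beta$.

\subsection{Localisation}

We have $\det M=\beta^d$ and $\|M^{\pm n}\|\leq(1+n)\beta^{\pm n}$. Translating $s$ has the same effect on $F_n$ as changing the phases, and
\[
F_{m+n}((\phi,\psi),s)=F_m(\phi,s)F_n(\psi,M^ms).
\]
Since $\log f$ is Lipschitz and $\sum_n\|M^{-n}\|<\infty$,
\begin{equation}\label{constant}
F_n(\phi,s)\approx F_n(\phi,s')\qquad\text{whenever }s-s'\in M^{-n}[-1,1]^d.
\end{equation}
Let $B'$ be a finite union of translates of $B$ which contains $B-M^{-m}B$ for all $m$. Substitute $s+M^{-m}s'$ for $s$, average over $s'\in B$ and use \eqref{constant}. This gives
\begin{equation}\label{recursion}
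Z_{m+n}(\phi,\psi)\lesssim\int_{B'}F_m(\phi,s)\,Z_n(\psi+w(M^ms))\,ds.
\end{equation}
In particular $\oZ_{m+n}\lesssim\oZ_m\oZ_n$, and so $\kappa=\lim\frac1n\log\oZ_n$ exists. We suppose for a contradiction that
\[
\kappa>\kappa_d+3c_0\qquad\text{for some }c_0>0.
\]

Given integers $0=t_0<t_1<\dots<t_I$, a \emph{cylinder of level $i$} is a non-empty set of the form $B\cap\bigcap_{j\leq i}M^{-t_j}(z_j+B)$ with $z_j\in\Z^d$. Its \emph{children} are the cylinders of level $i+1$ which it contains. For a bounded set $U\subset\R^d$ let
\[
N_h(U)=\sup_\phi\int_{U+M^{-h}[-1,1]^d}F_h(\phi,s)\,ds.
\]
If $U$ lies in a translate of $B$, then $N_h(U)\lesssim\oZ_h$.

\begin{lma}\label{tree}
Let $E\subseteq B$ be Borel. Suppose that $N_{t_{i+1}-t_i}(M^{t_i}(E\cap Q))\leq a_i$ for all $i<I$ and all cylinders $Q$ of level $i$. Then $\int_EF_{t_I}(\phi,s)\,ds\leq\prod_{i<I}(Ca_i)$ for all $\phi$, where $C=O(1)$.
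\end{lma}

\begin{proof}
Let $\Sigma_i=\beta^{-dt_i}\sum_Q\sup_{E\cap Q}F_{t_i}(\phi,\cdot)$, summed over the cylinders of level $i$ which meet $E$. Then $\Sigma_0\leq1$ and the integral is at most $\Sigma_I$. Put $h=t_{i+1}-t_i$. The images under $M^{t_i}$ of the children of $Q$ lie in distinct tiles $M^{-h}(z+B)$. Each tile has volume $\beta^{-dh}$, and $F_h$ is roughly constant on it by \eqref{constant}. The tiles of the children which meet $E$ lie in $M^{t_i}(E\cap Q)+M^{-h}[-1,1]^d$. Hence $\Sigma_{i+1}\lesssim a_i\Sigma_i$.
\end{proof}

A \emph{slab of width $\delta$} is the $\delta$-neighbourhood of a point if $d=1$, and of a line if $d=2$. Thin slabs carry less than the maximal weight.

\begin{lma}\label{slab}
Fix $\eps\in(0,1)$ and let $k=\lfloor\eps\ell\rfloor$. As $\ell\to\infty$, uniformly over $z\in\R^d$ and slabs $S$ of width $2\beta^{-k}$,
\[
N_\ell(S\cap(z+B))\leq\exp\big(\kappa\ell-2c_0k+o(\ell)\big).
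\]
\end{lma}

\begin{proof}
By covering and translation it suffices to bound $\int_{S\cap B}F_\ell$ for slabs of width $3\beta^{-k}$. If $d=1$, apply Lemma \ref{tree} with the times $0,k,\ell$. The first step contributes $O(\beta^{-k}(\max f)^k)\lesssim e^{\kappa_1k}$ and the second contributes $O(\oZ_{\ell-k})$, as required.

Now let $d=2$. Suppose that $U$ lies in a unit square and in a horizontal strip of height $\beta^{-h}$. Fubini's theorem and the case $d=1$ of Theorem \ref{uniform} give
\[
N_h(U)\leq\exp\big((\kappa_1-\chi)h+o(h)\big).
\]
Since $\kappa_1-\chi\leq\kappa_2$, we can fix $h$ such that $CN_h(U)\leq e^{(\kappa-2c_0)h}$ for all such $U$, with $C$ as in Lemma \ref{tree}.

If $S$ has direction $(a,b)$, then $M^tS$ lies within $O((1+t)\beta^{t-k})$ of a line with direction $(a+tb,b)$. So, for all but $O_h(\log k)$ integers $t\in[0,k]$, the intersection of $M^tS$ with any unit square lies in a horizontal strip of height $\beta^{-h}$. Apply Lemma \ref{tree} with the times $0,h,2h,\dots,h\lfloor k/h\rfloor,\ell$. The exceptional steps cost $e^{O_h(\log k)}$ in total, and the last step contributes $e^{\kappa(\ell-k)+o(\ell)}$.
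\end{proof}

\subsection{Flattening}

For $\phi\in\G^m$ let $\mu_\phi$ be the probability measure on $B$ with density $F_m(\phi,\cdot)/Z_m(\phi)$. When $Z_m(\phi)$ is nearly maximal, a fixed convolution power of $\mu_\phi$ is nearly uniform, after a small part of $\mu_\phi$ has been discarded.

\begin{prop}\label{flat}
For every $\eps\in(0,1/8)$ there are $r\in\mathbb N$ and $c_1>0$ with the following property. If $m$ is large and $Z_m(\phi)\geq e^{(\kappa-c_0\eps^2)m}$, then there is a measure $\mu'\leq\mu_\phi$ with $\mu'(B)\geq1-e^{-c_1m}$ and
\[
(\mu')^{*r}(z+M^{-m}B)\lesssim_\eps\beta^{-dm(1-8\eps)}\qquad\text{for all }z\in\R^d.
\]
\end{prop}

\begin{proof}
Let $\ell$ be large in terms of $\eps$, and put $k=\lfloor\eps\ell\rfloor$, $I=\lfloor m/\ell\rfloor$ and $r=\lceil\beta^{2\ell}\rceil$. We use the cylinders for the times $t_i=i\ell$. Let $s$ have law $\mu_\phi$, let $\mathcal F_i$ be generated by its cylinder of level $i$, and put
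\[
\xi_i=M^{i\ell}\big(\E[s\mid\mathcal F_{i+1}]-\E[s\mid\mathcal F_i]\big),\qquad\text{so that }|\xi_i|\leq2.
\]
Call a cylinder $Q$ of level $i<I$ \emph{degenerate} if the conditional covariance matrix of $\xi_i$ given $Q$ has an eigenvalue smaller than $\beta^{-4k}$. Let $\mu'$ be the restriction of $\mu_\phi$ to the points which lie in fewer than $2\eps I$ degenerate cylinders.

We first estimate the discarded mass. For a degenerate $Q$, choose a corresponding unit eigenvector $e$, and call a child \emph{central} if $|e\cdot\xi_i|\leq\beta^{-k}$ on it. By Chebyshev's inequality, the other children have total conditional probability at most $\beta^{-2k}$. Since $\|M^{-\ell}\|=o(\beta^{-k})$, the image under $M^{i\ell}$ of the union of the central children lies in a slab of width $2\beta^{-k}$.

A discarded point passes from a degenerate cylinder to a non-central child at least $\eps I$ times, or to a central child at least $\eps I$ times. The first event has probability at most $2^I\beta^{-2k\eps I}$. For the second, fix the set of levels involved and apply Lemmas \ref{tree} and \ref{slab}. Its probability is
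\[
\lesssim_\ell 2^I\exp\big(I(\kappa\ell+o(\ell))-2c_0k\eps I\big)\,e^{-(\kappa-c_0\eps^2)m}.
\]
Both bounds are exponentially small in $m$ if $\ell$ is large.

Now take independent copies $s^1,\dots,s^r$ of $s$, and let $\mathcal G_i$ be generated by their cylinders of level $i$. Define
\[
X_i=r^{-1/2}M^{i\ell}\big(\E[s^1+\dots+s^r\mid\mathcal G_i]-z\big).
\]
Then $X_{i+1}=M^\ell(X_i+r^{-1/2}Y_i)$, where $Y_i$ is the sum of the $r$ copies of $\xi_i$. Given $\mathcal G_i$, these copies are independent and centred. For large $\ell$ we have $|M^\ell y|\geq\beta^\ell|y|/(1+\ell)\geq|y|/\eps$. Hoeffding's inequality therefore gives
\begin{equation}\label{tail}
\E\big[e^{-|X_{i+1}|}\mid\mathcal G_i\big]\lesssim_\eps e^{-|X_i|/\eps}\leq e^{-|X_i|}.
\end{equation}

Call $i$ \emph{active} if at least half of the $r$ cylinders of level $i$ are non-degenerate. In that case the conditional covariance of $Y_i$ is at least $\sigma^2=r\beta^{-4k}/2$ in every direction. Its conditional characteristic function is then bounded by $e^{-\sigma^2|\zeta|^2/3}$ for $|\zeta|\leq1/4$. By Esseen's inequality \cite{esseen}, $Y_i$ lies in any given unit ball with conditional probability $O(\sigma^{-d})$. As $|X_{i+1}|\gtrsim|r^{1/2}X_i+Y_i|/\ell$, it follows that
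\[
\E\big[e^{-|X_{i+1}|}\mid\mathcal G_i\big]\lesssim\ell^d\beta^{-d\ell(1-2\eps)}.
\]
Take the geometric mean of this and the first bound in \eqref{tail}, with weights $1-\eps$ and $\eps$. For active $i$ we get
\[
\E\big[e^{-|X_{i+1}|}\mid\mathcal G_i\big]\lesssim_\eps\ell^d\beta^{-d\ell(1-3\eps)}e^{-|X_i|}.
\]
Let $A$ be the number of active $i<I$. Since activity of $i$ is $\mathcal G_i$-measurable, iteration yields
\[
\E\big[e^{-|X_I|}\beta^{d\ell(1-3\eps)A}\big]\leq(C_\eps\ell^d)^I\leq\beta^{d\eps m},
\]
where $C_\eps$ does not depend on $\ell$ and the last step holds for large $\ell$. If none of the $s^j$ is discarded, then $A\geq(1-4\eps)I$. If their sum lies in $z+M^{-m}B$, then $|X_I|=O_\ell(1)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Norms in the phases}

Let $C_*\in\mathbb N$ be a constant for which \eqref{dio} holds with $K$ the degree of $f$. Take $\eta\geq1_{[-1,1]}$ integrable with $\widehat\eta$ supported in $(-1,1)$, and let $\Lambda\geq\beta^{C_*n}$. Expand $F_n$ in characters and integrate the first coordinate of $s$ against $\eta(\cdot/\Lambda)$. Only the constant term survives, so
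\begin{equation}\label{average}
\int_{[-\Lambda,\Lambda]^d}F_n(\psi,s)\,ds\lesssim\Lambda^d\Big(\int f\Big)^n\leq\Lambda^de^{\kappa_dn}\qquad(\psi\in\G^n).
\end{equation}

For large $N$ put $n=\lfloor N/(C_*+1)\rfloor$ and $m=N-n$, so that $C_*n\leq m\leq C_*(n+1)$. Fix $\eps\in(0,1/8)$ with $16\eps\chi C_*<c_0$, and take $r$ and $c_1$ from Proposition \ref{flat}. Define
\[
R=\{\psi\in\G^n:Z_n(\psi)>e^{(\kappa-c_0)n}\},\qquad T_\phi h(\psi)=\int h(\psi+w(M^ms))\,d\mu_\phi(s).
\]
Each $T_\phi$ is a convolution operator on $\G^n$, and a contraction on every $L^q$.

\begin{lma}\label{improve}
There is $c_2>0$ such that, if $N$ is large and $Z_m(\phi)\geq e^{(\kappa-c_0\eps^2)m}$, then $\|T_\phi(h1_R)\|_2\leq e^{-c_2n}\|h\|_2$ for all $h\in L^2(\G^n)$.
\end{lma}

\begin{proof}
Define $T$ like $T_\phi$, using the measure $\mu'$ of Proposition \ref{flat}. Then $\|T_\phi-T\|\leq e^{-c_1m}$. The operator $K=(T^*)^rT^r$ has the form $Kh(\psi)=\int h(\psi+w(y))\,d\sigma(y)$. Here $\sigma$ is a symmetric measure on $M^m[-r,r]^d$ which gives mass $O_\eps(\beta^{-dm(1-8\eps)})$ to every unit cube. Since $1_R\leq e^{-(\kappa-c_0)n}Z_n$, applying \eqref{average} with $\Lambda\approx_\eps m\beta^m$ gives
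\begin{align*}
K1_R(\psi)&\leq e^{-(\kappa-c_0)n}\int F_n(\psi,s)\,\sigma(s-B)\,ds\\
&\lesssim_\eps m^2\beta^{16\eps m}e^{(\kappa_d-\kappa+c_0)n}.
\end{align*}
This is at most $e^{-c_0n}$ for large $N$. By Schur's test, $1_RK1_R$ has norm at most $e^{-c_0n}$, and so $\|T^r(h1_R)\|_2\leq e^{-c_0n/2}\|h\|_2$. Finally, $T$ is a Fourier multiplier. Plancherel's theorem and H\"older's inequality give $\|Tu\|_2\leq\|u\|_2^{1-1/r}\|T^ru\|_2^{1/r}$, which we apply to $u=h1_R$.
\end{proof}

We can now finish the proof of Theorem \ref{uniform}. Let
\[
\tau(q)=\limsup_{n\to\infty}\frac1n\log\|Z_n\|_{L^q(\G^n)}.
\]
Moving every phase by at most $\delta$ changes $Z_n$ by a factor $e^{O(\delta n)}$. Hence $\tau(q)\geq\kappa-O(\delta)-O(q^{-1}\log(1/\delta))$, and we can fix $q\geq2$ with $\tau(q)>\kappa-c_0\eps^2$. By \eqref{recursion} and translation invariance of Haar measure,
\[
\|Z_N\|_q\lesssim\Big(\int_{\G^m}Z_m(\phi)^q\,\|T_\phi Z_n\|_q^q\,d\phi\Big)^{1/q}.
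\]
If $\phi$ satisfies the hypothesis of Lemma \ref{improve}, then Jensen's inequality gives
\[
\|T_\phi(Z_n1_R)\|_q^q\leq\|T_\phi(Z_n^{q/2}1_R)\|_2^2\leq e^{-2c_2n}\|Z_n\|_q^q.
\]
Treating the remaining $\phi$, and the complement of $R$, trivially, we obtain
\[
\|Z_N\|_q\lesssim e^{(\kappa-c_0\eps^2)m}\|Z_n\|_q+\|Z_m\|_q\Big(e^{-2c_2n/q}\|Z_n\|_q+e^{(\kappa-c_0)n}\Big).
\]
Both $m$ and $n$ are comparable to $N$, so each of the three terms has exponential growth rate in $N$ strictly smaller than $\tau(q)$. This contradicts the definition of $\tau(q)$. \qed

\section{Decay for almost every parameter}\label{decaysection}

To first order, varying both $x$ and $\beta$ moves the sequence $x\beta^j$ by $(u+jv)\beta^j$. This is why we needed the case $d=2$.

\begin{prop}\label{decay}
Let the entries of $\omega$ be rationally independent, let $f$ be a strictly positive trigonometric polynomial on $\G$, and put $f_N(x,\beta)=\prod_{j<N}f(x\beta^j\omega)$. For almost all $\beta>1$,
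\[
\limsup_{N\to\infty}\frac1N\log\int_1^\beta f_N(x,\beta)\,dx\leq\log\max\Big\{\int_\G f,\ \beta^{-2}\max f\Big\}.
\]
\end{prop}

\begin{proof}
Fix $\eps>0$ and $\beta_0$ with $(\omega,\beta_0)$ Diophantine. The objects $M$, $F_\ell$, $\oZ_\ell$ and $\kappa_2$ will refer to $\beta_0$ and $d=2$. Let $\ell$ be large, let $J$ be a short open interval about $\beta_0$, and put $\Omega=[1,2\beta_0]\times J$. On $\Omega$ define
\[
\Theta_t(x,\beta)=x\beta^t\,(1,\ \beta/\beta_0-1).
\]
This map is injective, with Jacobian $x\beta^{2t}/\beta_0$. We have $\Theta_{t+1}=\Xi\circ\Theta_t$, where
\[
\Xi(U,V)=\beta_0(U+V,\ V+V^2/U).
\]
The map $\Xi$ is homogeneous of degree one and preserves $V/U$. On the half-line $V=0$, $U>0$, the derivative of $\Xi^j$ is $M^j$. Apply the mean value theorem in a thin convex cone about this half-line. If $J$ is short enough in terms of $\ell$, then for all $t\geq0$ and $\zeta,\zeta'\in\Omega$ with $s=\Theta_t(\zeta)-\Theta_t(\zeta')\in[-1,1]^2$,
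\begin{equation}\label{linear}
|\Theta_{t+j}(\zeta)-\Theta_{t+j}(\zeta')-M^js|\leq1/\ell\qquad(0\leq j\leq\ell).
\end{equation}

Let $\mathcal N_t$ be the sum, over the unit lattice squares $S$ which meet $\Theta_t(\Omega)$, of the supremum of $f_t$ on $\Theta_t^{-1}(S)$. We claim that
\[
\mathcal N_{t+\ell}\lesssim\beta_0^{2\ell}\,\oZ_\ell\,\mathcal N_t,
\]
with constant independent of $t$ and $\ell$. For each term of $\mathcal N_{t+\ell}$ choose a point $\zeta$ attaining the supremum up to a factor $2$. Group these points according to the square containing $\Theta_t(\zeta)$, and fix a reference point $\zeta'$ in each group. By \eqref{linear}, $f_{t+\ell}(\zeta)\lesssim f_t(\zeta)F_\ell(\phi,s)$, where $\phi$ depends only on $\zeta'$. Also by \eqref{linear}, each unit square contains $M^\ell s$ for only $O(1)$ members of the group. By \eqref{constant}, the sum of $F_\ell(\phi,s)$ over the group is therefore $O(\beta_0^{2\ell}\oZ_\ell)$. This proves the claim.

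By Theorem \ref{uniform} we may choose $\ell$ so that the claim gives $\mathcal N_t\lesssim\beta_0^{2t}e^{(\kappa_2+\eps)t}$ for all multiples $t$ of $\ell$. Shrinking $J$ and using the Jacobian, we get $\int_\Omega f_N\lesssim_\ell e^{(\kappa_2+2\eps)N}$ for all $N$. By Markov's inequality and the Borel--Cantelli lemma, the $\limsup$ in the statement is at most $\kappa_2+3\eps$ for almost all $\beta\in J$. We may assume that the claimed bound varies by less than $\eps$ on $J$. By Lemma \ref{diolemma}, countably many such intervals cover almost all of $(1,\infty)$. Letting $\eps\to0$ along a sequence completes the proof.
\end{proof}

\section{Frequencies with slow decay}\label{slowsection}

Throughout this section $d=1$ and $(\omega,\beta)$ is Diophantine. We turn the upper bound of Theorem \ref{uniform} into a lower bound, first for random phases and then for the phases which actually occur.

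\subsection{Random phases}

\begin{lma}\label{random}
Let $g$ be continuous on $\G$, with $\int e^g=1$ and $\int ge^g<\chi$. Define $Z_n$ using $f=e^g$. For every $\eps>0$, the Haar measure of $\{\phi:Z_n(\phi)<e^{-\eps n}\}$ is exponentially small in $n$.
\end{lma}

\begin{proof}
Changing one phase changes $\log Z_n$ by at most $2\|g\|_\infty$. By McDiarmid's inequality \cite{mcdiarmid},
\begin{equation}\label{mcd}
\mathbb P\big(|\log Z_n-\E\log Z_n|\geq u\big)\leq2e^{-cu^2/n}
\end{equation}
for some $c=c(g)>0$. It therefore suffices to prove $\E\log Z_n\geq-o(n)$.

On $\G^\ell$ let $\tilde f(y)=\min\{\exp\sum_jg(y_j),\,\beta^\ell\}$. By the law of large numbers for the measure $e^g\,dy$, we have $1/2\leq\int\tilde f\leq1$ for large $\ell$. For $n=r\ell$, let $\tilde Z\leq Z_n$ be the integral formed from $r$ blocks of $\tilde f$. Then $\E\tilde Z\geq2^{-r}$. The block form of Theorem \ref{uniform} gives $\sup\tilde Z\leq2^r$ for large $r$. Hence $Z_n\geq2^{-r-1}$ with probability at least $2^{-2r-1}$. Comparing with \eqref{mcd} yields $\E\log Z_n\geq-O(n/\sqrt\ell)$. This extends to all large $n$, because adding one factor changes $\log Z_n$ by at most $\|g\|_\infty$. Since $\ell$ was arbitrarily large, the result follows.
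\end{proof}

\subsection{A greedy construction}

Write $\varphi_j(x)=\varphi(x\beta^j\omega)$.

\begin{prop}\label{slow}
Let $0<q<q_c$ and $\delta>0$. There is a compact interval $J\subset(0,\delta)$ such that, for infinitely many $N$,
\[
\Big|\Big\{x\in J:\sum_{j<N}\varphi_j(x)\geq(P'(q)-\delta)N\Big\}\Big|\geq e^{-(H(q)+\delta)N}.
\]
\end{prop}

\begin{proof}
Let $e^g$ be the probability density proportional to $(W+\gamma)^q$, and put $D=\int ge^g$ and $a=\int\varphi e^g\leq0$. As $\gamma\to0$ we have $D\to H(q)<\chi$ and $a\to P'(q)$. Fix $\gamma$ so small that $D<\chi$ and both errors are less than $\delta/2$. Let $\eps>0$ be small, with $D+4\eps<\chi$. Let $n$ be large and put
\[
k=\lfloor\eps n\rfloor,\qquad L=n+2k+1.
\]
Implicit constants will not depend on $\eps$ or $n$. We will choose a random nested sequence of intervals, using two kinds of step.

\smallskip
\emph{Default steps.} A \emph{$t$-cell} is an interval $\beta^{-t}[i,i+1)$ with $i\in\Z$. Let $C_1$ be a large constant. Call a $t$-cell $J$ \emph{safe} if the numbers $\sup_J\varphi_j$, for $t-k\leq j<t$, are each at least $-\chi k/4$ and have sum at least $-C_1k$. The $k$-cell $J_0=\beta^{-k}[1,2)$ is safe. Indeed $\varphi_j(0)=0$, so $\sup_{J_0}\varphi_j=O(1)$ by the Tur\'an--Nazarov inequality on $[0,2\beta^{-k}]$.

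Let $J$ be a safe $t$-cell and let $k\leq h\leq L$. By \eqref{remez}, a union bound and Markov's inequality, the $x\in J$ with the following three properties fill at least a third of $J$.
\begin{enumerate}
\item[(a)] For $t-k\leq j<t+h-k$, the numbers $\varphi_j(x)$ are each at least $-\chi k/2$ and have sum at least $-O(h)$.
\item[(b)] For $t+h-k\leq j<t+h$, they are each at least $-\chi k/4$ and have sum at least $-C_1k$.
\item[(c)] The $(t+h)$-cell $J'$ containing $x$ lies in $J$.
\end{enumerate}
Here we used that $\sup_J\varphi_j=O(1)$ for $j\geq t$. A \emph{default step of length $h$} picks such an $x$ uniformly at random and passes to $J'$. The cell $J'$ is safe by (b). For the indices in (a), $W(x\beta^j\omega)$ is at least $\beta^{-k/2}$ and varies by $O(\beta^{-k})$ on $J'$. So the sum in (a) varies by at most $1$ on $J'$.

\smallskip
\emph{Tilted steps.} For $y=(y_0,\dots,y_{L-1})\in\G^L$ put $S(y)=\sum_{j=k+1}^{k+n}g(y_j)$. Let $\mathcal T\subset\G^L$ be the open set on which $\varphi(y_j)>-\chi k/4$ for all $j$, and
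\begin{gather*}
\sum_{j=0}^{k}\varphi(y_j)>-C_1k,\qquad\sum_{j=L-k}^{L-1}\varphi(y_j)>-C_1k,\\
\sum_{j=k+1}^{k+n}\varphi(y_j)>(a-\eps)n,\qquad S(y)<(D+\eps)n.
\end{gather*}
The measure $e^S\,dy$ is a product probability measure, and $\varphi$ has exponential tails under each factor. By Chernoff's bound, it gives exponentially small mass to the complement of $\mathcal T$.

Let $\mathbb H\subset\G^L$ be the subgroup on which the first component of $y_k$ vanishes. Since $\omega_1=1$, the map
\[
y(\phi,s)=\phi+(s\beta^{j-k}\omega)_{j<L}
\]
is a measure-preserving bijection from $\mathbb H\times[0,1)$ to $\G^L$. Put $h=L-k$. By inner regularity there is a continuous $\Theta:\mathbb H\times\R\to[0,1]$ which vanishes unless $y(\phi,s)\in\mathcal T$ and $2\beta^{-h}<s<1-2\beta^{-h}$, and which satisfies
\[
\int_{\mathbb H}\int_0^1(1-\Theta)\,e^{S}\,ds\,d\phi\leq e^{-c'n}
\]
for some $c'=c'(\eps)>0$. By Markov's inequality, $\int_0^1(1-\Theta)e^S\,ds\leq e^{-c'n/2}$ outside an exponentially small set of $\phi$. By Lemma \ref{random}, $\int_0^1e^S\,ds\geq e^{-\min\{\eps,c'/4\}n}$ outside another such set. Put
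\[
V(\phi)=\int_0^1\Theta(\phi,s)\,ds,\qquad v_0=e^{-(D+3\eps)n}.
\]
Since $S<(D+\eps)n$ wherever $\Theta>0$, we conclude that
\begin{equation}\label{badsmall}
\mathbb P(V\leq v_0)\leq e^{-cn}
\end{equation}
for some $c=c(\eps)\in(0,\chi)$ and all large $n$.

Let $J$ be a safe $(iL+k)$-cell, parametrised affinely by $s\in[0,1)$. On $J$ the block $(x\beta^{iL+j}\omega)_{j<L}$ equals $y(\phi,s)$ for a fixed $\phi\in\mathbb H$. Call $J$ \emph{good} if $V(\phi)>v_0$, and \emph{bad} otherwise. If $J$ is good, a \emph{tilted step} picks $s$ with density $\Theta(\phi,\cdot)/V(\phi)$ and passes to the $(i+1)L$-cell $J'$ containing this point. Then $J'\subset J$, and $J'$ is safe. As for default steps, throughout $J'$ we have
\[
\sum_{iL\leq j<(i+1)L-k}\varphi_j\geq(a-\eps)n-O(k).
\]
For every $s$ corresponding to a point of $J'$, the probability of choosing $J'$, divided by $|J'|/|J|$, is at most
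\[
\Pi(\phi,s):=\frac{\beta^h}{V(\phi)}\int_{|s'-s|\leq\beta^{-h}}\Theta(\phi,s')\,ds'.
\]
Note that $\int_0^1\Pi\,ds=2$ and $\Pi\leq2/v_0$. For a default step the corresponding ratio is at most $3$.

\smallskip
\emph{The construction.} Start from $J_0$ and repeat the following $r$ times. From a good cell make a tilted step, and from a bad cell make a default step of length $L-k$. In either case follow it with a default step of length $k$. Finally pick $x$ uniformly in the last cell. Put $N=rL$, and let $b$ be the number of rounds which began in a bad cell. Then
\begin{equation}\label{value}
\sum_{j<N}\varphi_j(x)\geq(a-O(\eps))N-O(nb).
\end{equation}
The density of $x$ is at most $\beta^k9^r$ times the product of the values of $\Pi$ over the good rounds.

It remains to show that bad rounds are rare. On $\mathbb H\times[0,1]$ consider the upper semicontinuous function
\[
\Pi\,1_{\{V\geq v_0\}}+e^{cn}1_{\{V\leq v_0\}}.
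\]
Taking the larger value where two points are identified, it defines an upper semicontinuous function $f_*$ on $\G^L$. By \eqref{badsmall} we have $\int f_*\leq3$, and $\max f_*\leq\beta^L$ for large $n$. The density bound and the block form of Theorem \ref{uniform} give, for large $r$,
\[
\E\,e^{cnb}\leq\beta^k9^r\int_0^1\prod_{i<r}f_*\big((x\beta^{iL+j}\omega)_{j<L}\big)\,dx\leq\beta^k36^r.
\]
So if $n$ is large in terms of $\eps$, and then $r$ is large, we have $b\leq\eps r$ with probability at least $1/2$. On this event the sum in \eqref{value} is at least $(a-O(\eps))N$. The density of $x$ is at most $\beta^k(18/v_0)^r$, so the event has Lebesgue measure at least $e^{-(D+4\eps)N}$. The proposition follows, with $J=\overline{J_0}$, on taking $\eps$ small and $n$ large.
\end{proof}

\section{The Fourier spectrum}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the upper bound. Let $(\omega,\beta)$ be Diophantine, which by Lemma \ref{diolemma} excludes only a set of dimension zero. Let $q<q_c$, and let $\delta$ be so small that $|\widehat{\nu_\lambda}|\geq1/2$ on $[0,\delta]$. By \eqref{product} and Proposition \ref{slow}, for infinitely many $N$ there is a set of frequencies $\xi\approx\beta^N$, of measure $\gtrsim\beta^Ne^{-(H(q)+\delta)N}$, on which
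\[
|\widehat{\nu_\lambda}(\xi)|\gtrsim e^{(P'(q)-\delta)N}.
\]
Inserting this in the definition of the spectrum and letting $\delta\to0$ gives
\[
\fs\nu_\lambda\leq\frac{\theta H(q)-2P'(q)}{\chi}\qquad(0\leq\theta\leq1).
\]
If $\theta>\theta_c$, take $q=2/\theta$. Otherwise let $q\to q_c$. In both cases the right hand side becomes $\Delta_\lambda(\theta)$.

For the lower bounds, fix $q=2/t$ and put $\sigma_d=\min\{-P(q)/\chi,\,d\}$. Choose a sequence of strictly positive trigonometric polynomials $f\geq W^q$ converging uniformly to $W^q$. For every $\eps>0$, one of them satisfies
\begin{equation}\label{moment}
\int_1^\beta f_N(x,\beta)\,dx\lesssim\beta^{-(\sigma_d-\eps)N}.
\end{equation}
This holds with $d=1$ whenever $(\omega,\beta)$ is Diophantine, by Theorem \ref{uniform}. It holds with $d=2$ for almost all $\beta$, simultaneously for all rational $q$, by Proposition \ref{decay}.

The function $f_N(\cdot,\beta)$ is roughly constant on intervals of length $\beta^{-N}$. So \eqref{product} and \eqref{moment} bound both the integral and the supremum of $|\widehat{\nu_\lambda}|^q$ on $[\beta^{N-1},\beta^N]$ by $O(\beta^{(1-\sigma_d+\eps)N})$. For $0<\theta\leq t$ it follows that
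\[
\int_{\beta^{N-1}}^{\beta^N}|\widehat{\nu_\lambda}(\xi)|^{2/\theta}\,d\xi\lesssim\beta^{(1-\sigma_d+\eps)Nt/\theta}.
\]
Summing over $N$, or using the supremum when $\theta=0$, we obtain
\[
\fs\nu_\lambda\geq\theta-t+t\sigma_d.
\]
With $d=2$ this is (2), first for rational $t$ and then for all $t$ by continuity.

With $d=1$ and $t=\theta$ it gives $\fs\nu_\lambda\geq\min\{-\theta P(2/\theta)/\chi,\,\theta\}$. For $\theta\geq\theta_c$ this is the lower bound in (1). For $0<\theta\leq\theta_c$ the minimum equals $\theta$, because
\[
-P(2/\theta)\geq-P(q_c)=\chi-q_cP'(q_c)\geq\chi.
\]
The case $\theta=0$ is trivial, and (1) is proved.

Finally, \eqref{condition} says that $-P(q_c)\leq2\chi$. For $t=\max\{\theta,\theta_c\}$ we then have $-P(2/t)\leq2\chi$, and the lower bound in (2) equals $\Delta_\lambda(\theta)$. Since $-qP'(q)$ is bounded, \eqref{condition} holds for all small $\lambda$. This proves (3).
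\end{proof}

\begin{proof}[Proof of Corollary \ref{bernoulli}]
Here $W(y)=|\cos\pi y|$, so
\[
e^{P(q)}=\frac{\Gamma(q/2+1/2)}{\sqrt\pi\,\Gamma(q/2+1)}.
\]
Gauss's integral for the digamma function gives
\[
-P'(q)=\int_0^\infty\frac{e^{-qt}}{e^t+1}\,dt<\frac1{2q}.
\]
Thus \eqref{condition} holds whenever $\chi\geq1/2$. The derivative of $\frac2q(-P(q)/\chi-1)$ is $\frac{2}{q^2}(1-H(q)/\chi)$. This function therefore attains its maximum at $q_c$, where it equals $-2P'(q_c)/\chi=\Delta_\lambda(0)$. The result follows from Theorem \ref{main}.
\end{proof}

Parts (1) and (2) of Theorem \ref{main} still give information when \eqref{condition} fails. For Bernoulli convolutions, $P(2)=-\log2$ and $H(2)=1-\log2$. It follows that
\[
\sd\nu_\lambda=\frac{\log2}{\log(1/\lambda)}\qquad\text{for almost all }\lambda<2^{-1/2}.
\]
Also $P'(0+)=-\log2$. Choosing $t$ in (2) so that $-P(2/t)=2\chi$, we find that for almost all $\lambda$,
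\[
(1-o(1))\frac{\log2}{\log(1/\lambda)}\leq\fd\nu_\lambda\leq\frac{2\log2}{\log(1/\lambda)},
\]
where $o(1)$ tends to zero as $\lambda\to1$.

Condition \eqref{condition} comes from the term $\beta^{-2}\max f$ in Theorem \ref{uniform}. This term cannot be removed from an estimate which is uniform in the phases, as one sees by placing every phase at a maximum of $f$. Going further would seem to require more information about the phases which actually occur.

\begin{ques}
Is $\fs\nu_\lambda=\Delta_\lambda(\theta)$ for almost every $\lambda\in(0,1)$? Does equality hold outside a set of parameters of Hausdorff dimension zero?
\end{ques}

\end{document}
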